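\documentclass{article}

\usepackage[english]{babel}
\usepackage[utf8]{inputenc}
\usepackage{amsmath, amssymb, amsthm}
\usepackage{fullpage}
\usepackage[pdfborder={0 0 0}]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fP}{\mathfrak{P}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\fN}{\mathfrak{N}}
\newcommand{\ee}{\mathbf{e}}
\newcommand{\mm}{\mathbf{m}}
\newcommand{\nn}{\mathbf{n}}
\newcommand{\SL}{\mathrm{SL}}
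\newcommand{\GL}{\mathrm{GL}}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\tr}{tr}

\title{Gross's order of vanishing conjecture in quadratic twist families}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{center}
\textbf{Abstract}
\end{center}
\noindent
Gross conjectured that the $p$-adic $L$-function of a totally odd character of a totally real field vanishes at $s=0$ to order exactly $r$, the number of primes above $p$ at which the character is trivial. We prove that every such character has infinitely many quadratic twists that satisfy the conjecture, where the twist may be taken trivial at any finite set of places. There is no restriction on the field, the character, the prime $p$ or the order $r$. It follows that Gross's $p$-adic regulator is non-zero for these twists. The proof uses no transcendence theory. We place the $p$-adic $L$-functions of all the twists in one Eisenstein family of half-integral weight, and show that an excess zero common to all of them would give an infinitesimal deformation of the Galois representation of a Tate curve that local duality forbids.

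\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

Ferrero and Greenberg \cite{FG} showed that the trivial zero at $s=0$ of a Kubota--Leopoldt $p$-adic $L$-function is always simple. For instance, let $\psi$ be the odd character of conductor $4$, let $p=5$ and let $\omega$ be the Teichm\"uller character. Then $L_5(0,\psi\omega)=0$, while their formula and that of Gross and Koblitz \cite{GK} give
\[
L_5'(0,\psi\omega)=\log_5(2+i), \qquad \text{where } i^2=-1 \text{ and } i\equiv 2 \bmod 5 .
\]
This is non-zero because $2+i$ is not a root of unity. Over a totally real field the zero can have higher order, and the logarithm becomes a determinant of logarithms. No known transcendence theorem shows in general that this determinant is non-zero. In this paper we prove that it is non-zero for infinitely many quadratic twists of any given character.

We fix a totally real field $F$ of degree $d$, with ring of integers $\OO_F$, different $\fd$ and ad\`ele ring $\A$, and we write $\OO_F^+$ for the set of totally positive integers. We also fix an arbitrary prime $p$ and an isomorphism $\mathbb{C}\cong\overline{\Q}_p$, and we normalise $\log_p$ by $\log_p p=0$. A \emph{character} of $F$ is a Hecke character $\psi=\prod\psi_v$ of finite order. The character of a quadratic extension $E/F$ is denoted by $\chi_E$, and that of $F(\sqrt{\xi})/F$ by $\chi_\xi$. For a finite set of primes $S$, we let $L_S(s,\psi)$ be the Euler product over the finite primes outside $S$.

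\subsection{The case of a single character}

Let $\NN$ be the set of non-negative even multiples of $p-1$. Put $u=1+p$ for odd $p$ and $u=5$ for $p=2$. Let $\Lambda=\OO_K[[T]]$, where $K/\Q_p$ is a finite extension containing the values of our characters. To \emph{specialise at} $n\in\NN$ means to set $T=u^n-1$. For $x\in\Z_p^\times$, the element $[x]=(1+T)^{\log_p x/\log_p u}$ specialises to $x^n$.

Let $\psi$ be totally odd and let $S$ contain the set $S_p$ of primes above $p$. Deligne and Ribet \cite{DR} constructed an element $\LL_S(\psi)$ of the fraction field of $\Lambda$ that specialises to $L_S(-n,\psi)$ at every $n\in\NN$. Its denominator vanishes at none of these points, and it lies in $\Lambda$ as soon as $\psi$ is ramified at some prime outside $S_p$. The $p$-adic $L$-function of $\psi$ is $L_p(s,\psi\omega)=\LL_{S_p}(\psi)(u^{-s}-1)$. Gross \cite{Gross} conjectured that
\begin{equation}\label{gross}
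\ord_{s=0}L_p(s,\psi\omega)=r(\psi), \qquad\text{where}\quad r(\psi)=\#\{\fp\in S_p \mid \psi_\fp=1\}.
\end{equation}
The inequality
\begin{equation}\label{lower}
\ord_{s=0}L_p(s,\psi\omega)\geq r(\psi)
\end{equation}
follows for odd $p$ from the main conjecture \cite{Wiles90}, and was proved for all $p$ by Charollois and Dasgupta \cite{CD} and by Spie{\ss} \cite{Spiess}. Following the case $r(\psi)=1$ in \cite{DDP, Ventullo}, Dasgupta, Kakde and Ventullo \cite{DKV} established Gross's formula
\begin{equation}\label{GS}
\frac{L_p^{(r)}(0,\psi\omega)}{r!}=\mathcal{R}_p(\psi)\,L(0,\psi)\prod_{\fp\in S_p,\ \psi_\fp\neq1}\big(1-\psi(\fp)\big), \qquad r=r(\psi).
\end{equation}
Here Gross's regulator $\mathcal{R}_p(\psi)$ is an $r\times r$ determinant of linear forms in logarithms of $p$-units. Equation \ref{gross} is therefore equivalent to $\mathcal{R}_p(\psi)\neq0$, which is one isotypic part of the Gross--Kuz'min conjecture.

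The Baker--Brumer theorem gives this non-vanishing when $r(\psi)\leq 1$ \cite{Gross}, and when $\psi$ cuts out an abelian extension of $\Q$ \cite{Greenberg}. Hofer and Kleine \cite{HK} constructed further examples with $r(\psi)$ arbitrarily large, over suitably chosen base fields. The best general result is that of Maksoud \cite{Maksoud}, who deduced from the work of Waldschmidt and Roy that the regulator matrix has at least half of the expected rank, and who also proved new special cases. Already for $r(\psi)=2$, the general problem is of the same type as the four exponentials conjecture.

\subsection{The case of a twist family}

Twisting $\psi$ by a quadratic character that is trivial at the places above $p$ and $\infty$ changes neither its parity nor the number $r(\psi)$. It is natural to ask whether Gross's conjecture holds somewhere in this family. To our knowledge, for general $F$ and $\psi$ with $r(\psi)\geq2$, it was not known to hold for even one member. Our main result answers the question in all cases.

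\begin{theorem}\label{main}
Let $F$ be a totally real field, $p$ a prime and $\psi$ a totally odd character of $F$. Let $\Sigma$ be a finite set of places containing those above $p$ and $\infty$. There are infinitely many quadratic characters $\eta$ of $F$ such that $\eta_v=1$ for all $v\in\Sigma$ and
\[
\ord_{s=0}L_p(s,\psi\eta\omega)=r(\psi\eta)=r(\psi).
\]
For each of them, Gross's regulator $\mathcal{R}_p(\psi\eta)$ is non-zero.
\end{theorem}

We also obtain a lower bound for the number of these twists, in terms of their conductors $\mathfrak{f}_\eta$.

\begin{theorem}\label{count}
For every $\vartheta<1/2$, the sum of $\Nm(\mathfrak{f}_\eta)^{-\vartheta}$ over the characters $\eta$ of Theorem \ref{main} diverges. In particular, there are arbitrarily large $X$ for which more than $X^{\vartheta}$ of them satisfy $\Nm(\mathfrak{f}_\eta)\leq X$.
\end{theorem}

\subsection{Parallels with elliptic curves}

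Theorem \ref{main} resembles the theorems of Bump, Friedberg and Hoffstein \cite{BFH} and of Murty and Murty \cite{MM}, which produce quadratic twists of an elliptic curve whose $L$-function has only the zero forced by its sign. In our setting the forced zero may have any order. For $F=\Q$, Jochnowitz \cite{Joch} used forms of half-integral weight to study first derivatives of $p$-adic $L$-functions of quadratic characters; see also \cite{Byeon, Ito}. Over totally real fields, Naito \cite{Naito} used the trace formula to study quadratic characters without a trivial zero.

Our proof relies on a closer link with elliptic curves. Shimura \cite{Shimura75} expressed the symmetric square $L$-function as an integral against the product of a theta series and an Eisenstein series of half-integral weight. The coefficients of this Eisenstein series are $L$-values of quadratic twists \cite{Cohen, Shimura85}, a fact that Zagier \cite{Zagier} also exploited. For an elliptic curve with multiplicative reduction at $p$, the $p$-adic symmetric square $L$-function has a trivial zero. Its derivative was computed in unpublished work of Greenberg and Tilouine, and by Rosso \cite{Rosso} over totally real fields with one prime above $p$, using the method of Greenberg and Stevens \cite{GrSt}. Rosso also points out that, with several primes above $p$, one still obtains a formula for the derivative in the weight direction.

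We read such a formula backwards. Each prime contributes an $\LL$-invariant that is purely local, so the leading term is a product of logarithms and is easily made non-zero. This bounds from above the order of vanishing of the coefficients of the Eisenstein series. Proposition \ref{sieve} below is a form of the factorisation underlying the improved $p$-adic $L$-function of \cite{Rosso}, and Proposition \ref{wild} is a form of the Galois-theoretic computation in \cite{GrSt}. We prove both in the generality that we need.

\subsection{Outline of the paper}

In Section \ref{eis} we choose an auxiliary elliptic curve, with newform $f$. For each $n\in\NN$ we build a Hilbert modular form $g_n$ of weight $n+2$ out of the values at $-n$ of the $L$-functions of all the twists. We then show that $g_0$ is not orthogonal to $f$.

Section \ref{hecke} studies infinitesimal deformations of the Galois representation of $f$. The outcome is that near $f$, for each bad prime $v$ of the curve, the Hecke operator $U_v^2-1$ divides the weight variable $T$.

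In Section \ref{proofs} we interpolate the $g_n$ and apply a product of $z$ of the operators $U_v^2-1$. Only twists with the required local behaviour survive, and each of them contributes a multiple of $T^z$. By the previous two sections the result is not a multiple of $T^{z+1}$, which proves Theorem \ref{main}. A counting argument then gives Theorem \ref{count}.

\begin{remark}
We do not prove Equation \ref{gross} for $\psi$ itself, and the argument does not identify the twists that satisfy it. It also treats one $\overline{\Q}_p$-valued character at a time, so it does not give the Gross--Kuz'min conjecture for the whole field cut out by $\psi\eta$.
\end{remark}

\section{Eisenstein series of half-integral weight}\label{eis}

\subsection{Auxiliary choices}

Fix $\psi$ and $\Sigma$ as in Theorem \ref{main}. By weak approximation there is a totally odd quadratic character $\eta_0$ that is trivial at the finite places of $\Sigma$. We will work with the totally even character
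\[
\chi=\psi\eta_0 .
\]

\begin{lemma}\label{curve}
There is a modular semistable elliptic curve $A/F$ with bad reduction at any prescribed finite set of primes, and with the following property. At each $\fp\in S_p$ it is a Tate curve, whose parameter $q_A$ lies in $\Q_p$ and satisfies $\log_p q_A\neq0$.
\end{lemma}
\begin{proof}
The curve $y^2+xy=x^3+b$ has $c_4=1$ and discriminant $-b(1+432b)$. For a positive integer $b$ it is therefore semistable, and it has split multiplicative reduction at the primes dividing $b$. Take $b$ divisible by the prescribed primes, with $b\equiv p^3u \bmod p^6$. Then $q_A\in -b(1+p^3\Z_p)$, so that $\log_pq_A\equiv\log_pu\not\equiv0 \bmod p^3$. These $b$ give infinitely many $j$-invariants, and only finitely many $j$-invariants in $F$ belong to non-modular curves \cite[Theorem 5]{FLS}.
\end{proof}

Let $S$ be the set of all bad primes of $A$, and let $\fN$ be their product. We choose $A$ so that $S$ contains the finite places of $\Sigma$, the primes dividing $2\fd$, the primes at which $\chi$ is ramified, and a set of generators of the narrow class group. Put
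\[
Z=\{v\in S\mid \chi_v=1\} \qquad\text{and}\qquad z=\#Z .
\]

\begin{definition}
A totally imaginary quadratic extension $E/F$ is \emph{admissible} if every prime of $S$ splits in $E$. It is \emph{good} if, in addition, the character $\chi\chi_E$ satisfies Equation \ref{gross}.
\end{definition}

For admissible $E$, the character $\eta=\eta_0\chi_E$ is trivial at every place of $\Sigma$, and $\psi\eta=\chi\chi_E$. Our task is thus to find good fields.

\begin{lemma}\label{order}
If $E$ is admissible, then $\LL_S(\chi\chi_E)$ vanishes at $T=0$ to order at least $z$. The order is exactly $z$ if and only if $E$ is good.
\end{lemma}
\begin{proof}
The characters $\chi\chi_E$ and $\chi$ have the same components at $S$, so $r(\chi\chi_E)=\#(Z\cap S_p)$. We pass from $\LL_{S_p}$ to $\LL_S$ by multiplying by $1-\chi(v)[\Nm v]$ for each $v\in S\setminus S_p$, where $\chi(v)=0$ if $\chi_v$ is ramified. Since $\log_p\Nm v\neq0$, this factor has a simple zero at $T=0$ if $v\in Z$. Otherwise it has no zero there. Now apply Equation \ref{lower}.
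\end{proof}

\subsection{Computing Fourier coefficients}

Let $B\subset\SL_2$ be the upper triangular subgroup, with unipotent radical $N$, and write
\[
\mm(a)=\begin{pmatrix}a&0\\0&a^{-1}\end{pmatrix},\qquad \nn(b)=\begin{pmatrix}1&b\\0&1\end{pmatrix},\qquad w=\begin{pmatrix}0&-1\\1&0\end{pmatrix}.
\]
Let $\ee$ be the character of $\A/F$ that equals $e^{2\pi i x}$ at each real place. The metaplectic double cover of $\SL_2(\A)$ splits over $\SL_2(F)$, over $N(\A)$, and over $\SL_2(\OO_v)$ for $v\notin S$. It acts on the Schwartz space $\mathcal{S}(\A)$ through the Weil representation $\Omega$. If $\widetilde{m}$ lifts $\mm(a)$, then
\[
\Omega(\nn(b))\phi(t)=\ee(bt^2)\phi(t) \qquad\text{and}\qquad \Omega(\widetilde m)\phi(t)=\gamma(\widetilde m)|a|^{1/2}\phi(at)
\]
for a genuine unitary character $\gamma$. As $\Omega(w)$ is a multiple of the Fourier transform, we have $\gamma(w\widetilde mw^{-1})=\gamma(\widetilde m)$. Let $I(s)=\bigotimes I_v(s)$ be the space of smooth functions on the cover such that
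\[
\Phi(\nn(b)\widetilde mg)=\gamma(\widetilde m)^{-1}\chi(a)|a|^{s+1}\Phi(g).
\]
For $\tau=x+iy$ in the product of $d$ upper half planes, put $g_\tau=\nn(x)\mm(\sqrt y)$ and $q^\xi=e^{2\pi i\operatorname{Tr}(\xi\tau)}$. We identify an automorphic form $\varphi$ of parallel weight $k$ with the function $\Nm(y)^{-k/2}\varphi(g_\tau)$.

Fix $n\in\NN$ and put $l=n+3/2$ and $s_n=-n-1/2$. We consider sections $\Phi$ of $I(s)$ of the following shape. At a real place, $\Phi_v$ is the vector of weight $l$ with $\Phi_v(1)=1$, which exists because $\chi_v=1$ and $l+1/2$ is even. At a prime $v\notin S$ it is the spherical vector with $\Phi_v(1)=1$. The component $\Phi_S$ is any holomorphic section. Define
\[
\mathcal{E}(g,s)=L_S(2s+1,\chi^2)\sum_{h\in B(F)\backslash\SL_2(F)}\Phi(hg),\qquad
J_{\xi,v}(g)=\int_{F_v}\Phi_v(w\nn(b)g)\,\ee(-\xi b)\,db,
\]
and define $J_{\xi,S}$ in the same way from $\Phi_S$. For $v\notin S$ and non-zero $\xi\in\OO_v$, let $c=\lfloor\ord_v(\xi)/2\rfloor$ and
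\[
Q_v(\xi,Y)=\sum_{j=0}^{c}(\Nm v\cdot Y^2)^j-\chi_{-\xi}(v)\,Y\sum_{j=0}^{c-1}(\Nm v\cdot Y^2)^j\in\Z[Y].
\]
For totally positive $\xi\in F$ that is integral outside $S$, set
\begin{equation}\label{cohen}
C_n(\xi)=L_S(-n,\chi\chi_{-\xi})\prod_{v\notin S}Q_v\big(\xi,\chi(v)\Nm v^{\,n}\big).
\end{equation}
Set $C_n(0)=L_S(-1-2n,\chi^2)$, and $C_n(\xi)=0$ for all other $\xi$. The following computation is classical \cite{Cohen, Shimura85}. We include it because the sign in $\chi_{-\xi}$ matters later.

\begin{prop}\label{fourier}
The series $\mathcal{E}(g,s)$ is holomorphic at $s=s_n$, and its value there depends only on the value of $\Phi_S$ at $s_n$. This value is a holomorphic Hilbert modular form of weight $l$, with expansion
\[
c_n\sum_{\xi\in F}J_{\xi,S}(1)\,C_n(\xi)\,q^\xi
\]
for a constant $c_n\neq0$ that does not depend on $\Phi_S$.
\end{prop}
\begin{proof}
For large $\operatorname{Re}(s)$, the Bruhat decomposition gives
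\[
\mathcal{E}(g,s)=L_S(2s+1,\chi^2)\Big(\Phi(g)+\sum_{\xi\in F}\prod_vJ_{\xi,v}(g_v)\Big).
\]
We continue each Fourier coefficient to $s=s_n$.

Let $v\notin S$ be finite and put $Y=\chi(v)\Nm v^{-s-1/2}$. For $g\in \nn(b)\mm(a)\SL_2(\OO_v)$, the spherical vector equals $\overline{\Omega(g)1_{\OO_v}(0)}\cdot\chi(a)|a|^{s+1/2}$. Hence $\Phi_v(w\nn(b))=Y^k\int_{\OO_v}\ee(-bt^2)\,dt$ when $\max(1,|b|)=\Nm v^k$. It follows that $J_{\xi,v}(1)=0$ for $\xi\notin\OO_v$, and that for $\xi\in\OO_v$
\[
J_{\xi,v}(1)=(1-Y)\sum_{k\geq0}\#\{t \bmod v^k\mid t^2\equiv-\xi\}\,Y^k=
\begin{cases}
\dfrac{1-Y^2}{1-\chi_{-\xi}(v)Y}\,Q_v(\xi,Y)&\text{if }\xi\neq0;\\[2ex]
\dfrac{1-Y^2}{1-\Nm v\cdot Y^2}&\text{if }\xi=0.
\end{cases}
\]
The factors $1-Y^2$ cancel $L_S(2s+1,\chi^2)$. The denominators produce $L_S(s+1/2,\chi\chi_{-\xi})$ and $L_S(2s,\chi^2)$ respectively, and both are holomorphic at $s_n$.

For $v\in S$, the integral $J_{\xi,v}$ is entire if $\xi\neq0$. If $\xi=0$, its tail is a geometric series with poles only on $\operatorname{Re}(s)=0$.

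At a real place, put $\kappa_1=(s+1+l)/2$ and $\kappa_2=(s+1-l)/2$. Up to a non-zero constant,
\[
y^{-l/2}J_{\xi,v}(g_\tau)=y^{\kappa_2}\int_{\mathbb{R}}(b+\tau)^{-\kappa_1}(b+\overline\tau)^{-\kappa_2}e^{-2\pi i\xi b}\,db .
\]
This continues holomorphically to all $(\kappa_1,\kappa_2)$ with $\kappa_1+\kappa_2\notin\Z$; see \cite[\S7.2]{Miyake}. At $s_n$ we have $(\kappa_1,\kappa_2)=(1,-n-1/2)$. For $\kappa_1=1$, $\operatorname{Re}(\kappa_2)>0$ and $\xi\geq0$, we may close the contour in the lower half plane. The residue at $b=-\tau$ gives the value $-2\pi i(-2i)^{-\kappa_2}e^{2\pi i\xi\tau}$, and by continuation this formula holds at $s_n$.

Thus $\mathcal{E}$ is holomorphic at $s_n$ for every holomorphic section. A section that vanishes at $s_n$ is $s-s_n$ times another one, so the value depends only on the section at $s_n$. Finally, since $n$ is even and $S$ is non-empty, $L_S(-n,\chi')=0$ for every character $\chi'$ that is trivial at some real place. This removes the non-zero $\xi$ that are not totally positive. For the same reason $L_S(-2n,\chi^2)=0$, which removes the term $\Phi(g)$.
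\end{proof}

\subsection{A product of integral weight}

Extend $\phi_S\in\mathcal{S}(F_S)$ to $\phi\in\mathcal{S}(\A)$ by taking $1_{\OO_v}$ at the primes outside $S$ and $e^{-2\pi t^2}$ at the real places. The theta series $\theta(g)=\sum_{t\in F}\Omega(g)\phi(t)$ has weight $1/2$ and expansion $\sum\phi_S(t)q^{t^2}$, where $t$ runs over the $S$-integers. By Proposition \ref{fourier}, the rule
\[
P(\phi_S\otimes\Phi_S)=c_n^{-1}\,\theta\cdot\mathcal{E}(\,\cdot\,,s_n)
\]
defines an $\SL_2(F_S)$-equivariant map from $V_n=\bigotimes_{v\in S}\mathcal{S}(F_v)\otimes I_v(s_n)$ to holomorphic forms of weight $n+2$.

For $v\in S$, let $I_v'\subset I_v(s_n)$ consist of the $\Phi_v$ with $\Phi_v(1)=0$. These correspond bijectively to the Schwartz functions $b\mapsto\Phi_v(w\nn(b))$, and hence to their Fourier transforms $\xi\mapsto J_{\xi,v}(1)$. So we may identify $\mathcal{S}(F_v)\otimes I_v'$ with the space of Schwartz functions $\Psi(t,\xi)$ on $F_v^2$. The group $B(F_v)$ preserves this space, and a change of variables shows that it acts by
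\begin{equation}\label{borel}
\nn(b)\Psi(t,\xi)=\ee\big(b(t^2+\xi)\big)\Psi(t,\xi),\qquad \mm(a)\Psi(t,\xi)=\chi_v(a)^{-1}|a|^{n+2}\,\Psi(at,a^2\xi).
\end{equation}
We define $x_n=\bigotimes x_{n,v}\in V_n$ by
\[
x_{n,v}(t,\xi)=\phi^0_v(t)\,1_{\OO_v}(\xi),\qquad\text{where}\quad
\phi^0_v=\begin{cases}1_{\OO_v}&\text{if }v\in Z;\\ \chi_v\cdot1_{\OO_v^\times}&\text{if }v\in S\setminus Z.\end{cases}
\]
With $\phi^0=\prod_{v\in S}\phi_v^0$, we obtain
\begin{equation}\label{product}
P(x_n)=\sum_{m\in\OO_F}\Big(\sum_{t\in\OO_F}\phi^0(t)\,C_n(m-t^2)\Big)q^m .
\end{equation}

Let $M_k$ be the space of holomorphic Hilbert modular forms of even parallel weight $k$ for the group
\[
\Gamma=\left\{\begin{pmatrix}a&b\\c&a'\end{pmatrix}\ \middle|\ a,a'\in\OO_F,\ b\in\fd^{-1},\ c\in\fN\fd,\ aa'-bc\in\OO_F^{\times}\cap\OO_F^+\right\}.
\]
For $\alpha\in\OO_F^+$ with no prime factor outside $S$, let $U_\alpha$ send $\sum a(m)q^m$ to $\sum_{m\in\OO_F}a(\alpha m)q^m$. Let $\mathcal{U}$ be a set of representatives for the totally positive units modulo the squares of units.

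\begin{lemma}\label{level}
If $\alpha$ is divisible by a sufficiently high power of $\fN$, then for every $n\in\NN$ the form
\[
g_n=\sum_{\nu\in\mathcal{U}}U_{\nu\alpha^2}P(x_n)
\]
lies in $M_{n+2}$.
\end{lemma}
\begin{proof}
By Equation \ref{borel}, the vector $x_{n,v}$ is fixed by $\mm(\OO_v^\times)$. It is also fixed by an open subgroup that does not depend on $n$. Indeed, changing $n$ multiplies the section $\Phi_v(g)$ by a power of $|c|$, where $(c,a')$ is the bottom row of $g$. The ratio $a'/c$ is bounded on the support of $\Phi_v$, so small right translations do not change $|c|$ there.

For $\alpha$ as in the statement, $\mm(\alpha)x_n$ is therefore fixed by the diagonal and the lower unipotent parts of the Iwahori subgroup $\{b\in\fd_S^{-1},\ c\in\fN\fd_S\}$ of $\SL_2(F_S)$. By the Iwahori factorisation, its average over $\nn(\fd_S^{-1})$ is fixed by the whole subgroup. On $q$-expansions, $\mm(\alpha)$ followed by this average is a positive multiple of $U_{\alpha^2}$. So $U_{\alpha^2}P(x_n)$ is modular for $\Gamma\cap\SL_2(F)$, and the sum over $\mathcal{U}$ is its trace to $\Gamma$.
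\end{proof}

\subsection{The Rankin--Selberg integral}

Let $\pi$ be the unitary cuspidal representation of $\mathrm{PGL}_2(\A)$ attached to $A$. It is unramified outside $S$. For $v\in S$ it is the twist of the Steinberg representation by an unramified character $\mu_v$ with $\mu_v^2=1$. Take the vectors of $\pi$ that are holomorphic of weight $2$ and spherical outside $S$, and let $\mathcal{A}$ be the space of their restrictions to $\SL_2(\A)$. As a representation of $\SL_2(F_S)$, it is a product of Steinberg representations, and so it is irreducible.

In the Kirillov model, $\varphi\in\mathcal{A}$ corresponds to a function $\mathcal{K}_\varphi$ on $F_S^\times$. The coefficient of $q^m$ in $\varphi$ is $\Nm(m)\mathcal{K}_\varphi(m)\mathcal{K}^S(m)$, where $\mathcal{K}^S$ is the normalised spherical Kirillov function outside $S$. When all the components of $y$ are small, we have
\[
\mathcal{K}_\varphi(y)=j(\varphi)\prod_{v\in S}\mu_v(y_v)|y_v|
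\]
for a non-zero linear form $j$ on $\mathcal{A}$, which satisfies $j(\nn(b)\mm(a)\varphi)=|a|^2j(\varphi)$. The function $\prod\mu_v|\cdot|1_{\OO_v}$ corresponds to the component $f\in M_2$ of the newform of $A$ at the trivial narrow class. Comparing coefficients, we find that
\begin{equation}\label{jacquet}
U_{\alpha^2}\varphi=j(\varphi)f
\end{equation}
once $\alpha$ is divisible by a sufficiently high power of $\fN$. Let $\mathrm{pr}$ denote the orthogonal projection from automorphic forms onto $\mathcal{A}$. It commutes with $\SL_2(F_S)$.

\begin{lemma}\label{rankin}
The map $\mathrm{pr}\circ P\colon V_0\to\mathcal{A}$ is surjective.
\end{lemma}
\begin{proof}
It is enough to show that the map is non-zero. Let $\varphi\in\mathcal{A}$ have Whittaker function $\prod W_v$. We unfold the Eisenstein series as in \cite{Shimura75, GJ}, and then the sum over $t\in F^\times$ in $\theta$. For large $\operatorname{Re}(s)$ this gives, up to a non-zero constant,
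\[
\int_{\SL_2(F)\backslash\SL_2(\A)}\theta(g)\,\mathcal{E}(g,s)\,\overline{\varphi(g)}\,dg=L_S(2s+1,\chi^2)\prod_v\mathcal{I}_v(s),
\]
where
\[
\mathcal{I}_v(s)=\int_{N(F_v)\backslash\SL_2(F_v)}\overline{W_v(g)}\ \Omega(g)\phi_v(1)\ \Phi_v(g)\,dg .
\]
By the Iwasawa decomposition, $\mathcal{I}_v(s)$ is a finite combination of integrals of the form
\begin{equation}\label{torus}
\int_{F_v^\times}\overline{W_v(\mm(a))}\,\phi_v(a)\,\chi_v(a)\,|a|^{s-1/2}\,d^\times a .
\end{equation}

For finite $v\notin S$, let $\lambda_\pi(v^k)$ denote the unitarily normalised Hecke eigenvalues. With $Y$ as before,
\[
\mathcal{I}_v(s)=\sum_{k\geq0}\lambda_\pi(v^{2k})Y^k=(1-Y^2)\,L_v(s+\tfrac12,\Pi),\qquad\text{where}\quad \Pi=\Sym^2\pi\otimes\chi .
\]
At a real place, $\mathcal{I}_v(s)$ is a non-zero multiple of $\int_0^\infty y^{s/2+3/4}e^{-4\pi y}\,dy/y$, which is finite and non-zero at $s_0=-1/2$. For $v\in S$ we have $W_v(\mm(a))=O(|a|^2)$, so $\mathcal{I}_v(s)$ converges absolutely for $\operatorname{Re}(s)>-3/2$. Choose $W_v$ with $W_v(1)\neq0$, and let $\phi_v$ be the indicator function of a small neighbourhood of $1$. Let $\Phi_v$ be supported, modulo $B(F_v)$, on a small open subgroup, on which it equals $1$. Then $\mathcal{I}_v(s_0)$ is a positive multiple of the integral (\ref{torus}), and it is non-zero.

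By analytic continuation, the global integral at $s_0$ is now a non-zero multiple of $L_S(0,\Pi)$. As $\pi$ has a Steinberg component, it is not dihedral, so $\Pi$ is cuspidal on $\GL_3$ \cite{GJ}. Its completed $L$-function is non-zero at $0$, by the functional equation and the non-vanishing at $1$ \cite{JS}. The omitted local factors are $\Gamma_{\mathbb{R}}(s+1)\Gamma_{\mathbb{C}}(s+1)$ at the real places and $L(s+1,\chi_v)$ at $v\in S$. None of them has a pole at $0$, so $L_S(0,\Pi)\neq0$.
\end{proof}

The next lemma lets us pass to our particular vector without evaluating any ramified integral.

\begin{lemma}\label{test}
Let $v\in S$, and let $\ell$ be a linear form on $\mathcal{S}(F_v)\otimes I_v(s_0)$ with $\ell(\nn(b)\mm(a)x)=|a|^2\ell(x)$ for all $a$, $b$ and $x$. If $\ell(x_{0,v})=0$, then $\ell=0$.
\end{lemma}
\begin{proof}
First restrict $\ell$ to $\mathcal{S}(F_v)\otimes I_v'$. By the first formula of (\ref{borel}), the value $\ell(\Psi)$ depends only on the restriction of $\Psi$ to the curve $\xi=-t^2$. So $\ell(\Psi)=D(t\mapsto\Psi(t,-t^2))$ for a distribution $D$ on $F_v$. By the second formula, $D(h(a\,\cdot))=\chi_v(a)D(h)$ for every test function $h$. Such distributions form a line \cite{Weil}. If $\chi_v=1$, it is spanned by $h\mapsto h(0)$. Otherwise it is spanned by an extension of $\chi_v^{-1}(t)\,d^\times t$ from $F_v^\times$. In both cases the generator is non-zero on $\phi_v^0$. Since $D(\phi_v^0)=\ell(x_{0,v})=0$, we find $D=0$.

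Hence $\ell$ factors through $\phi\otimes\Phi\mapsto\Phi(1)\phi$. Invariance under $N(F_v)$ makes it a multiple of $\phi(0)\Phi(1)$. This form transforms under $\mm(a)$ by $\chi_v(a)|a|$, which differs from $|a|^2$. So $\ell=0$.
\end{proof}

\begin{prop}\label{petersson}
If $\alpha$ is divisible by a sufficiently high power of $\fN$, then the Petersson product $\langle g_0,f\rangle$ is non-zero.
\end{prop}
\begin{proof}
By Lemma \ref{rankin}, the linear form $\ell=j\circ\mathrm{pr}\circ P$ on $V_0$ is non-zero. Applying Lemma \ref{test} at each prime of $S$ in turn, we get $\ell(x_0)\neq0$. The operator $U_{\alpha^2}$ comes from the action of $\SL_2(F_S)$, so it commutes with $\mathrm{pr}$. Equation \ref{jacquet} then gives $\mathrm{pr}(U_{\alpha^2}P(x_0))=\ell(x_0)f$. For $\nu\in\mathcal{U}$, the operator $U_\nu$ is unitary and fixes $f$. So all the terms of $g_0$ have the same non-zero product with $f$.
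\end{proof}

From now on we fix an $\alpha$ that is divisible by $2\fN$ and for which Lemma \ref{level} and Proposition \ref{petersson} hold.

\section{A divisibility in the Hecke algebra}\label{hecke}

\subsection{Ordinary forms and their Galois representations}

In the language of \cite{Shimura78}, the space $M_k$ is the component at the trivial narrow class of the space of forms of level $\Gamma_0(\fN)$, with arbitrary unramified central character. It has a basis of forms with integer coefficients, and it is stable under the Hecke operators of narrowly principal ideals. These include the $U_\alpha$ and, for each totally positive generator $\lambda$ of a prime outside $S$, the operator
\begin{equation}\label{Tlambda}
T_\lambda\sum a(m)q^m=\sum\big(a(\lambda m)+\Nm\lambda^{k-1}a(m/\lambda)\big)q^m .
\end{equation}
For $v\in S$, let $\varpi_v\in\OO_F^+$ generate the least positive power of $v$ that is narrowly principal, and put $U_v=U_{\varpi_v}$. Let $e=\lim U_p^{k!}$ be the ordinary projector, where $U_p$ is the operator $U_\alpha$ for $\alpha=p$. Define
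\[
\TT\subset\prod_{n\in\NN}\operatorname{End}(eM_{n+2})
\]
to be the $\Lambda$-algebra generated by the $T_\lambda$ and by the $U_\fp$ for $\fp\in S_p$. Here $\Lambda$ acts on the factor $n$ by specialisation at $n$.

Let $H$ be the narrow Hilbert class field of $F$, let $G_H$ be its absolute Galois group, and let $\varepsilon$ be the $p$-adic cyclotomic character. For each $v\in S$, fix a prime of $H$ above $v$, with completion $H_v$, decomposition group $G_v$ and inertia group $G_v^0$. We use the following results of Hida \cite{Hida} and Wiles \cite{Wiles88}.

\begin{theorem}\label{hidawiles}
The algebra $\TT$ is a finite $\Lambda$-module, and each $eM_{n+2}$ has a basis of eigenvectors for $\TT$. To each eigenvector $g$ there is attached a continuous semisimple representation $\rho_g\colon G_H\to\GL_2(\overline{\Q}_p)$ with determinant $\varepsilon^{n+1}$ and with the following properties.
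\begin{itemize}
\item It is unramified outside $S$, and its trace on a Frobenius element above $\lambda$ is the eigenvalue of $T_\lambda$.
\item For $\fp\in S_p$, its restriction to $G_\fp$ has an unramified quotient of rank one, on which Frobenius acts by the eigenvalue of $U_\fp$.
\item For $v\in S\setminus S_p$, either $\rho_g$ is trivial on $G_v^0$, or $U_v^2g=\Nm(\varpi_v)^ng$.
\end{itemize}
\end{theorem}

The last property is the usual formula for the eigenvalue at a prime that exactly divides the level of a newform. The theorem is usually stated for cusp forms. As $\fN$ is squarefree, on ordinary Eisenstein series we have $T_\lambda=1+\Nm\lambda^{n+1}$, $U_\fp=1$ and $\rho_g=\varepsilon^{n+1}\oplus1$, so it holds for these too.

The compact ring $\TT$ is a closed subring of $\prod_g\overline{\Q}_p$. By Chebotarev's theorem, the traces of the $\rho_g$ therefore come from a continuous pseudocharacter
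\[
\mathcal{T}\colon G_H\to\TT,
\]
which is unramified outside $S$. The form $f$ is an eigenvector in $eM_2$ with integer eigenvalues, and $U_\fp f=f$ for $\fp\in S_p$. Let $\fP\subset\TT$ be the prime ideal that annihilates $f$. It contains $T$, and its residue field is $K$. The representation $\rho_f$ is given by the Tate module of $A$. It is absolutely irreducible, because $A$ has no complex multiplication.

\subsection{Deforming the Tate curve}

\begin{prop}\label{wild}
For $\fp\in S_p$, the element $U_\fp^2-1$ divides $T$ in the localisation $\TT_\fP$.
\end{prop}
\begin{proof}
Consider the local ring $R=\TT_\fP/(U_\fp^2-1,\ T\fP)$. If $T=0$ in $R$, then $(1-y)T$ is a multiple of $U_\fp^2-1$ for some $y\in\fP\TT_\fP$, and we are done. So suppose that $T\neq0$ in $R$. Then $TR=KT$ is a line and $T^2=0$. It follows that $R$ is a finite-dimensional $K$-algebra and that $\TT\to R$ is continuous. Also $U_\fp=1$ in $R$, because $U_\fp+1$ is a unit.

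As $\rho_f$ is absolutely irreducible, $\mathcal{T}$ is the trace of a continuous representation $\rho\colon G_H\to\GL_2(R)$ that lifts $\rho_f$, and the image of $\rho$ spans the algebra of $2\times2$ matrices over $R$ \cite{Nyssen, Rouquier}. Its determinant is $\varepsilon[\varepsilon]$.

We first determine the shape of $\rho$ on $G_\fp$. Let $\delta\colon G_\fp\to\TT^\times$ be the unramified character that sends Frobenius to $U_\fp$, and put $\delta'=\varepsilon[\varepsilon]\delta^{-1}$. For $\sigma_1,\sigma_2\in G_\fp$ and $\sigma\in G_H$, we have
\[
\mathcal{T}\big(\sigma\,(\sigma_1-\delta'(\sigma_1))(\sigma_2-\delta(\sigma_2))\big)=0,
\]
because this holds for every $\rho_g$. In $R$ we have $\delta=1$ and $\delta'=\varepsilon[\varepsilon]$, so
\[
\big(\rho(\sigma_1)-\delta'(\sigma_1)\big)\big(\rho(\sigma_2)-1\big)=0 .
\]
Choose $\sigma_1$ with $\varepsilon(\sigma_1)\neq1$. Taking $\sigma_2=\sigma_1$, we see that the kernel of $\rho(\sigma_1)-\delta'(\sigma_1)$ is a direct summand of $R^2$. Reduction modulo $\fP$ shows that it has rank one. It contains the image of $\rho(\sigma_2)-1$ for every $\sigma_2$. Hence $\rho|_{G_\fp}$ is an extension of the trivial character by $\varepsilon[\varepsilon]$. Let $x\in H^1(G_\fp,R(\varepsilon[\varepsilon]))$ be its class. By Tate's uniformisation, the reduction $\overline{x}\in H^1(G_\fp,K(1))$ is a non-zero multiple of the Kummer class of $q_A$.

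In $R$ we have $[\varepsilon]=1+T\log_p\varepsilon/\log_pu$. The connecting map of the exact sequence
\[
0\to KT(1)\to R(\varepsilon[\varepsilon])\to(R/TR)(1)\to0
\]
therefore sends $x \bmod T$ to a non-zero multiple of $\log_p\varepsilon\cup\overline{x}$. As $x \bmod T$ lifts to $x$, this cup product is zero. On the other hand, by local class field theory, the cup product of $\log_p\varepsilon$ with the Kummer class of $q_A$ has invariant
\[
\pm\log_p\Nm_{H_\fp/\Q_p}(q_A)=\pm[H_\fp:\Q_p]\log_pq_A .
\]
This is non-zero by Lemma \ref{curve}, which is a contradiction.
\end{proof}

\subsection{The primes away from \texorpdfstring{$p$}{p}}

At the remaining primes of $S$, a similar relation holds for a simpler reason.

\begin{corollary}\label{relation}
There are $t_1\in\TT$ and $t_2\in\TT\setminus\fP$ such that, on $eM_{n+2}$ for every $n\in\NN$,
\[
t_1\prod_{v\in Z}(U_v^2-1)=t_2\,T^z .
\]
\end{corollary}
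\begin{proof}
All the operators commute and $\fP$ is prime. So it is enough to find, for each $v\in Z$, a relation $t_1(U_v^2-1)=t_2T$ with $t_2\notin\fP$. For $v\in S_p$ this follows from Proposition \ref{wild} by clearing denominators.

Let $v\notin S_p$. The representation $\rho_f$ is absolutely irreducible and non-trivial on $G_v^0$. So there are $\sigma\in G_H$ and $\sigma_0\in G_v^0$ such that $t_1=\mathcal{T}(\sigma\sigma_0)-\mathcal{T}(\sigma)$ is not in $\fP$. This element kills every eigenvector $g$ for which $\rho_g$ is trivial on $G_v^0$. By the last part of Theorem \ref{hidawiles},
\[
t_1(U_v^2-1)=t_1\big([\Nm\varpi_v]-1\big).
\]
Finally, $[\Nm\varpi_v]-1$ has a simple zero at $T=0$.
\end{proof}

\section{Proofs of the main theorems}\label{proofs}

\subsection{Isolating the admissible twists}

By Equation \ref{cohen}, for $\xi\in\OO_F^+$ the numbers $C_n(\xi)$ are the specialisations of
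\[
\LL_S(\chi\chi_{-\xi})\prod_{v\notin S}Q_v\big(\xi,\chi(v)[\Nm v]\big).
\]
By \cite{DR}, the numbers $C_n(0)$ are also the specialisations of an element of the fraction field of $\Lambda$ with no pole at any $n\in\NN$. Only finitely many quadratic twists of $\chi$ are unramified outside $p$. So all of these elements have a common denominator $\Delta\in\Lambda$ with $\Delta(0)\neq0$. Let $\mathbf{C}(\xi)\in\Lambda$ be their products with $\Delta$, and put $\mathbf{C}(\xi)=0$ for the other $\xi\in\OO_F$. Define
\[
\mathbf{a}(m)=\sum_{t\in\OO_F}\phi^0(t)\,\mathbf{C}(m-t^2),\qquad
\mathcal{G}=\sum_{m\in\OO_F}\sum_{\nu\in\mathcal{U}}\mathbf{a}(\nu\alpha^2m)\,q^m,\qquad
\mathcal{F}=\prod_{v\in Z}(U_v^2-1)\,\mathcal{G}.
\]
By Equation \ref{product}, the series $\mathcal{G}$ specialises at $n$ to $\Delta(u^n-1)g_n$. For $I\subset Z$, write $\varpi_I=\prod_{v\in I}\varpi_v$.

\begin{prop}\label{sieve}
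The series $\mathcal{F}$ has no constant term. For $m\in\OO_F^+$, its coefficient of $q^m$ is an $\OO_K$-linear combination of elements $\mathbf{C}(\xi)$, where
\[
\xi=\nu\alpha^2\varpi_Z^2m-t^2\in\OO_F^+\qquad(\nu\in\mathcal{U},\ t\in\OO_F)
\]
and where the field $F(\sqrt{-\xi})$ is admissible. In particular, $\mathcal{F}$ is divisible by $T^z$.
\end{prop}
\begin{proof}
If $Z$ is non-empty, then any factor $U_v^2-1$ kills the constant term. If $Z$ is empty, then $\phi^0(0)=0$, so $\mathbf{a}(0)=0$.

Let $v\in Z$. For $\xi\in\OO_F$ we have $\mathbf{C}(\varpi_v^2\xi)=\mathbf{C}(\xi)$, because $\varpi_v$ is an $S$-unit. We also have $\chi_{v'}(\varpi_v)=1$ at every place $v'$ that is not in $S\setminus Z$. As $\chi$ is trivial on $F^\times$, this gives $\prod_{v'\in S\setminus Z}\chi_{v'}(\varpi_v)=1$. Hence $\phi^0(\varpi_vt)=\phi^0(t)$ for $t\in\OO_F$.

Now put $m'=\nu\alpha^2\varpi_Z^2m$. For $I\subset Z$, these two invariances show that
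\[
\mathbf{a}(m'/\varpi_I^2)=\sum_{t\in\varpi_I\OO_F}\phi^0(t)\,\mathbf{C}(m'-t^2).
\]
By inclusion and exclusion, the contribution of $\nu$ to the coefficient of $q^m$ in $\mathcal{F}$ is
\[
\sum_{I\subset Z}(-1)^{\#I}\,\mathbf{a}(m'/\varpi_I^2)=\sum_{\substack{t\in\OO_F\\ \varpi_v\nmid t\text{ for all }v\in Z}}\phi^0(t)\,\mathbf{C}(m'-t^2).
\]
Consider a non-zero term on the right. Then $t$ is a unit at the primes of $S\setminus Z$, and $\ord_vt<\ord_v\varpi_v$ for $v\in Z$. So for every $v\in S$ we have $m'/t^2\in\alpha^2\OO_v\subset4v\OO_v$. Therefore $-\xi=t^2(1-m'/t^2)$ is a non-zero square in $F_v$. Since $\mathbf{C}(\xi)\neq0$, the element $\xi$ is totally positive, and $F(\sqrt{-\xi})$ is admissible. The last claim follows from Lemma \ref{order}.
\end{proof}

\subsection{Proof of Theorem \ref{main}}

For each $n$, the forms $U_p^{k!}g_n$ converge to $eg_n$, uniformly in their coefficients. The specialisations embed the compact ring $\Lambda$ in $\prod_n\OO_K$, and so they define its topology. It follows that $U_p^{k!}\mathcal{G}$ converges, uniformly in its coefficients, to a series $e\mathcal{G}$ that specialises to $\Delta(u^n-1)eg_n$. In the same way $U_p^{k!}\mathcal{F}$ converges to $e\mathcal{F}=\prod_{v\in Z}(U_v^2-1)e\mathcal{G}$. As the ideal $T^z\Lambda$ is closed, Proposition \ref{sieve} allows us to write
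\begin{equation}\label{leading}
e\mathcal{F}\equiv T^z\sum_{m\in\OO_F^+}b(m)q^m \mod T^{z+1},\qquad\text{with } b(m)\in\OO_K .
\end{equation}

Consider the $q$-series over $\Lambda$ that specialise into $eM_{n+2}$ at every $n\in\NN$. The algebra $\TT$ acts on them through Equation \ref{Tlambda}, with $\Nm\lambda\cdot[\Nm\lambda]$ in place of $\Nm\lambda^{k-1}$. If all the coefficients of such a series lie in an ideal of $\Lambda$, then the same holds after applying any element of $\TT$.

\begin{prop}\label{nonzero}
There is an $m_1\in\OO_F^+$ with $b(m_1)\neq0$.
\end{prop}
\begin{proof}
By Corollary \ref{relation} we have $t_1e\mathcal{F}=T^z\,t_2e\mathcal{G}$, since this holds at every specialisation. If every $b(m)$ were zero, then the left hand side would be divisible by $T^{z+1}$. So $t_2e\mathcal{G}$ would be divisible by $T$, and specialising at $0$ would give $t_2eg_0=0$.

However, $f$ comes from a newform of level $\fN$. The orthogonal complement of a newform is stable under all the Hecke operators, so
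\[
\langle t_2eg_0,f\rangle=t_2(f)\,\langle g_0,f\rangle,
\]
where $t_2(f)$ is the eigenvalue of $t_2$ on $f$. The first factor is non-zero because $t_2\notin\fP$, and the second by Proposition \ref{petersson}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By Proposition \ref{nonzero}, the series $e\mathcal{F}$ is not divisible by $T^{z+1}$, and hence neither is $\mathcal{F}$. By Proposition \ref{sieve}, there is an admissible field $E$ for which $\LL_S(\chi\chi_E)$ vanishes at $T=0$ to order at most $z$. By Lemma \ref{order}, this field is good. So $\eta=\eta_0\chi_E$ has order at most two, it is trivial at $\Sigma$, and $\psi\eta$ satisfies Equation \ref{gross}.

To obtain infinitely many such characters, suppose that $E_1,\dots,E_k$ have been found. Repeat the construction with the same $\chi$, and with a curve $A$ whose bad primes also include an inert prime of each $E_i$. The resulting field differs from all the $E_i$. The statement about regulators follows from Equation \ref{GS}.
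\end{proof}

\subsection{Proof of Theorem \ref{count}}

We now keep $A$ and $S$ fixed. Let $D_E$ and $h_E$ denote the absolute value of the discriminant and the class number of a field $E$.

\begin{lemma}\label{represent}
There are $\beta\in\OO_F^+$ and a finite Galois extension $L/F$, which contains $H$ and is unramified at the primes outside $S$, with the following property. Let $\lambda_0,\lambda\in\OO_F^+$ generate distinct primes that do not divide $\beta$ and that split completely in $L$. Then
\begin{equation}\label{norm}
\nu\beta\lambda_0\lambda=t^2+\xi
\end{equation}
for some $\nu\in\mathcal{U}$, $t\in\OO_F$ and $\xi\in\OO_F^+$ such that $F(\sqrt{-\xi})$ is good.
\end{lemma}
\begin{proof}
Choose $k\geq1$ with $4b(m_1)\not\equiv0 \bmod p^k$. By uniform convergence, there is an $M$ with $U_p^M\mathcal{F}\equiv e\mathcal{F} \bmod (p^k,T^{z+1})$. Put $\beta=\alpha^2\varpi_Z^2p^Mm_1$. The ideal $(p^k,T)\TT$ is open, so we can choose $L$ such that $\mathcal{T}\equiv2$ modulo this ideal on the absolute Galois group of $L$.

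For $\lambda$ as in the statement we then have $T_\lambda-2\in(p^k,T)\TT$. By Equations \ref{Tlambda} and \ref{leading}, this gives $b(\lambda m)\equiv2b(m) \bmod p^k$ whenever $\lambda\nmid m$. The same holds for $\lambda_0$, so $b(m_1\lambda_0\lambda)\equiv4b(m_1)\not\equiv0 \bmod p^k$. Hence the coefficient of $\mathcal{F}$ at $p^Mm_1\lambda_0\lambda$ is not divisible by $T^{z+1}$. We conclude by Proposition \ref{sieve} and Lemma \ref{order}.
\end{proof}

\begin{lemma}\label{inert}
Given finitely many admissible fields, there are infinitely many primes of $F$ that split completely in $L$ and are inert in each of these fields.
\end{lemma}
\begin{proof}
By Chebotarev's theorem, it is enough to show that no product of an odd number of their characters factors through $\mathrm{Gal}(L/F)$. Such a product is totally odd and trivial at every prime of $S$. If it factored through $\mathrm{Gal}(L/F)$, it would be unramified at all finite primes. It would then be trivial, because $S$ generates the narrow class group. This contradicts its being odd.
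\end{proof}

We use two standard estimates for totally imaginary quadratic extensions $E/F$. Their regulators are bounded, so the Brauer--Siegel theorem gives $h_E\gg D_E^{\vartheta}$ for every $\vartheta<1/2$. Secondly, we apply the Brun--Titchmarsh theorem of \cite{TZ} to the Hilbert class field of $E$. It gives a constant $c>0$, depending only on $d$, such that for large $X$ and $D_E\leq X^c$, each ideal class of $E$ contains $O(X/(h_E\log X))$ primes of norm at most $X$.

\begin{proof}[Proof of Theorem \ref{count}]
The conductor of $\eta_0\chi_E$ has norm $O(D_E)$. So we may assume, for a contradiction, that $\sum D_E^{-\vartheta}$ converges for some $0<\vartheta<1/2$. Here and below, all sums run over good fields.

Fix a large number $D_0$. By Lemma \ref{inert}, choose $\lambda_0$ as in Lemma \ref{represent} that is inert in every good field with $D_E\leq D_0$. For large $X$, there are $\gg X/\log X$ primes $(\lambda)$ of norm at most $X$ to which Lemma \ref{represent} applies, with an implied constant depending only on $L$. We choose each generator $\lambda$ with all its conjugates of size $O(X^{1/d})$, and we assign to it a good field $E=F(\sqrt{-\xi})$ from Equation \ref{norm}. The principal ideal $(t+\sqrt{-\xi})$ of $E$ has relative norm $(\beta\lambda_0\lambda)$. So $\lambda_0$ is not inert in $E$, and $D_E>D_0$. We bound the number of $\lambda$ assigned to a given $E$ in two ways.

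Suppose first that $D_E\leq X^c$. The ideal $(t+\sqrt{-\xi})$ is the product of a prime of relative norm $(\lambda)$ and an ideal of relative norm $(\beta\lambda_0)$. The number of ideals of the second kind is at most twice the number of divisors of $(\beta)$. So the prime lies in one of boundedly many ideal classes. The number of $\lambda$ is therefore $O(X/(h_E\log X))$, with an implied constant independent of $D_0$ and $\lambda_0$.

For the other fields we count solutions of Equation \ref{norm}, and we allow constants to depend on $\lambda_0$. All the conjugates of $t$ and $\sqrt{-\xi}$ have size $O(X^{1/2d})$. This leaves $O(X^{1/2})$ choices for $t$. The element $\sqrt{-\xi}$ lies in the lattice, of rank $d$, of purely imaginary integers of $E$. For any non-zero $y$ in this lattice, the discriminant of $E/F$ divides $4y^2$, so some conjugate of $y$ has size $\gg D_E^{1/2d}$. A packing argument leaves $O((X/D_E)^{1/2})$ choices for $\xi$. The number of $\lambda$ is therefore $O(X/D_E^{1/2})$.

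Adding up over the good fields, we find
\[
\frac{X}{\log X}\ \leq\ c_1\frac{X}{\log X}\sum_{D_E>D_0}D_E^{-\vartheta}\ +\ c_2X\sum_{D_E>X^c}D_E^{-1/2},
\]
where $c_1$ is independent of $D_0$ and neither constant depends on $X$. The last sum is $O(X^{-c(1/2-\vartheta)})$. Letting $X$ tend to infinity gives $1\leq c_1\sum_{D_E>D_0}D_E^{-\vartheta}$. For large $D_0$, this contradicts the convergence of the series.
\end{proof}

\end{document}
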